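\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Pf}{\operatorname{Pf}}

\title[Totally geodesic submanifolds and rigidity]
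{Totally geodesic submanifolds, holonomy invariance and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed negatively curved manifold is locally symmetric as soon as
a positive measure set of its geodesics lie in proper totally geodesic submanifolds
of dimension at least two. If the tangent vectors to closed totally geodesic
submanifolds are dense, then the manifold is also arithmetic. The metric is only
assumed smooth, and the codimension is arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

A submanifold $L$ of a Riemannian manifold $M$ is \emph{totally geodesic} if its
geodesics are geodesics of $M$. In this paper such submanifolds are always connected,
complete and immersed, with $2\le\dim L<\dim M$. They need not be closed.

Symmetric spaces have many of them. In a negatively curved symmetric space of
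dimension at least three, every geodesic lies in a totally geodesic hyperbolic plane.
The classical converse is Cartan's axiom of planes: if every tangent $2$-plane is
tangent to a totally geodesic surface, then the curvature is constant. It is much
weaker to ask for one submanifold through each geodesic. This holds in complex
hyperbolic space, and Lin and Schmidt~\cite{LS} found complete negatively curved
examples that are not even locally homogeneous.

\subsection{Totally geodesic submanifolds of closed manifolds}

Our main result says that the only closed examples are the locally symmetric ones.

\begin{main}\label{t.main}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge3$
with negative sectional curvature. Let $Z\subset T^1M$ be the set of unit vectors
tangent to some totally geodesic submanifold. Then $Z$ is closed, and either
\begin{enumerate}
\item $Z$ has zero Liouville measure, or
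\item $M$ is locally symmetric, and $Z=T^1M$.
\end{enumerate}
\end{main}

\begin{maincor}\label{c.main}
Let $M$ be as above. Suppose that the unit vectors tangent to closed totally geodesic
submanifolds are dense in $T^1M$, or just that their closure has positive measure.
Then $M$ is an arithmetic locally symmetric space.
\end{maincor}

A real or complex hyperbolic manifold of finite volume with infinitely many maximal
closed totally geodesic submanifolds is arithmetic. This is due to Bader, Fisher,
Miller and Stover~\cite{BFMS1,BFMS2}; see also Margulis and Mohammadi~\cite{MM} and
Baldi and Ullmo~\cite{BU}. In variable curvature the closest result is that of Filip,
Fisher and Lowe~\cite{FFL}: a closed negatively curved \emph{analytic} manifold with
infinitely many closed totally geodesic \emph{hypersurfaces} has constant curvature.
They raise the problem of smooth metrics and higher codimension, where complex and
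quaternionic hyperbolic manifolds must also appear in the answer.
Corollary~\ref{c.main} solves this problem for families that become dense in $T^1M$,
in particular for those that equidistribute. We prove nothing about infinite
families whose tangent vectors accumulate only on a null set.

When the frame flow of $M$ is ergodic, Theorem~\ref{t.main} reduces to Cartan's
theorem. Ergodicity is known in odd dimensions other than seven~\cite{BG} and under
pinching assumptions~\cite{CLMS,ZZ}, but it fails for K\"ahler manifolds. We assume
neither ergodicity nor pinching.

\subsection{Holonomy invariance and homogeneity}

The plan of the proof resembles that of Avila, Viana and Wilkinson~\cite{AVW}. They consider
a family of measures on center leaves that has no regularity to begin with.
Vanishing Lyapunov exponents make the family invariant under stable and unstable
holonomies. These holonomies act transitively, so the leaves are homogeneous, and
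homogeneity embeds the dynamics in the action of a larger group.

We work with the closed set of tangent spaces to totally geodesic
submanifolds. The cocycle is parallel transport, whose exponents vanish. The new
observation is that two deformations of a totally geodesic submanifold determine
a Killing field on it. Together with holonomy invariance, this shows that the
submanifolds are symmetric spaces (Section~\ref{s.start}). The geodesic flow then
becomes part of a local $\so(k+1,1)$ symmetry (Section~\ref{s.embed}).

From this point on the problem is related to hyperbolic rank rigidity, studied by
Hamenst\"adt~\cite{Ham}, Constantine~\cite{Con}, and Connell, Nguyen and
Spatzier~\cite{CNS}. Their theorems need either an ergodic frame flow or parallel
fields that realize an extreme value of the curvature. We have neither. Instead we
borrow from Benoist, Foulon and Labourie~\cite{BFL} the idea of applying Gromov's
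open orbit theorem and studying the Killing algebra at a periodic point. Their rigid
structure comes from a smooth Anosov splitting, and ours from the totally geodesic
submanifolds. Two cases result. One involves the Lie algebra $G_2$ and is excluded
in Section~\ref{s.exceptional}. In the other we compute the curvature directly
(Section~\ref{s.clifford}).

\section{Preliminaries}

\subsection{The geodesic flow}

Let $\pi:T^1M\to M$ be the projection and $\varphi_t$ the geodesic flow, with
generator $X$. We write $\nabla$ for the Levi-Civita connection pulled back to
$\pi^*TM$, and a prime for $\nabla_X$. We use
$R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$, and $R_v=R(\cdot,v)v$ is the Jacobi
operator on $v^\perp$. Adjoints are denoted by a star.

A tangent vector $\xi$ to $T^1M$ at $v$ is a pair $(y_\xi,z_\xi)$, where
$y_\xi=D\pi(\xi)$ and $z_\xi=\nabla_\xi v\in v^\perp$. For a Jacobi field $Y$ along
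the geodesic $\gamma_v$ we have $D\varphi_t(Y(0),Y'(0))=(Y(t),Y'(t))$. Brackets are
given by
\begin{equation}\label{e.bracket}
[\xi,\eta]=\big(\nabla_\xi y_\eta-\nabla_\eta y_\xi,\;
\nabla_\xi z_\eta-\nabla_\eta z_\xi-R(y_\xi,y_\eta)v\big).
\end{equation}
The flow preserves the contact form $\alpha(\xi)=\langle v,y_\xi\rangle$ and
\[
\omega(\xi,\eta)=d\alpha(\xi,\eta)
=\langle z_\xi,y_\eta\rangle-\langle y_\xi,z_\eta\rangle .
\]
Since the curvature is negative, the flow is Anosov, with
$\ker\alpha=E^s\oplus E^u$. It is ergodic for Liouville measure and its periodic
points are dense. A normal Jacobi field that is bounded on $\RR$ vanishes.

\subsection{Rigid geometric structures}\label{ss.rigid}

We use geometric structures of algebraic type in the sense of Gromov~\cite{Gr}.
Examples are tensor fields, the projective class of the $1$-jet of a nowhere
vanishing tensor field, and finite lists of these. A \emph{Killing field} of a
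structure is a vector field whose local flow preserves it. The structure is
\emph{rigid} if, for some $r$, an $(r+1)$-jet of diffeomorphism preserving it is
determined by its $r$-jet.

We check rigidity as follows. Suppose the manifold is compact and the structure
includes some tensor fields. Let $\mathfrak a_x$ be the Lie algebra of endomorphisms
of the tangent space at $x$ that annihilate these tensors. The $(r+1)$-jets at $x$
that preserve the tensors and have trivial $r$-jet form the prolongation
$\mathfrak a_x^{(r)}$. If $\mathfrak a_x\otimes\CC$ has no element of rank one, then
$\mathfrak a_x^{(r)}=0$ for large $r$ (see \cite{GQS}), and this vanishing is an open
condition on $x$. So the structure is rigid if no $\mathfrak a_x\otimes\CC$ has an
element of rank one.

\begin{theorem}[Gromov \cite{Gr}; see also \cite{Be}]\label{t.gromov}
Suppose that a smooth rigid structure of algebraic type is preserved by a flow with
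a dense orbit. Then there is an open dense set $\cO$, any two points of which are
related by a local diffeomorphism preserving the structure. At each $p\in\cO$ the
germs of Killing fields form a finite dimensional Lie algebra, and their values at
$p$ span the tangent space.
\end{theorem}

\section{Parallel transport and an invariance principle}

Parallel transport along geodesics defines the \emph{frame flow} on the
$O(n-1)$-bundle over $T^1M$ of linear isometries $e:\RR^{n-1}\to v^\perp$. It acts
isometrically on fibers. For such cocycles the invariance principle of \cite{AV}
has an older and stronger form.

\begin{theorem}[Brin \cite{Br}; see also \cite{Le,CLMS}]\label{t.brin}
There are a closed subgroup $H\subset O(n-1)$ and a smooth invariant principal
$H$-subbundle $P\to T^1M$ on which the frame flow is ergodic for the natural smooth
measure.
\end{theorem}

Fix a frame $e_0\in P$ whose forward orbit accumulates on all of $P$, and let $v_0$
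be its base vector. Let $\cG_j$ be the bundle of pairs $(v,E)$, where
$E\subset v^\perp$ is a subspace of dimension $j$. Parallel transport defines a flow
on $\cG_j$ too.

\begin{lemma}\label{l.invariance}
Every closed invariant set $\cZ\subset\cG_j$ that projects onto $T^1M$ contains a
smooth compact invariant subbundle $\cY\to T^1M$ with the following properties:
\begin{enumerate}
\item the forward orbit of some point $(v_0,E_0)\in\cY$ accumulates on all of $\cY$;
\item a point of $\cG_j$ that is forward or backward asymptotic to a point of $\cY$
belongs to $\cY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $(v_0,E_0)\in\cZ$ and let $\cY$ consist of the subspaces $e\,e_0^{-1}E_0$ with
$e\in P$. This is a smooth subbundle. It satisfies (1), so it is contained in $\cZ$.
The fiberwise distance to $\cY$ is a continuous invariant function on $\cG_j$, which
gives (2).
\end{proof}

Call $\kappa\in\RR$ a \emph{parallel eigenvalue} if there is a nonzero smooth vector
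bundle $\cE(v)\subset v^\perp$ over $T^1M$, parallel along geodesics, on which
$R_v=\kappa$.

\begin{lemma}\label{l.eigenvalue}
Suppose that $v$ has a dense orbit and that $\gamma_v$ carries a nonzero parallel
normal field $w$ with $R_{\dot\gamma_v}w=\kappa w$, where $\kappa$ is a constant.
Then $\kappa$ is a parallel eigenvalue.
\end{lemma}

\begin{proof}
For $u\in T^1M$, let $\cE_\kappa(u)$ be the space of initial values of such fields
along $\gamma_u$. The union of these spaces is closed and invariant, so all of them
are nonzero. Put $E=e_0^{-1}\cE_\kappa(v_0)$. Taking limits along the orbit of $e_0$,
we get $eE\subset\cE_\kappa(u)$ for each $e\in P$ over $u$. For $u=v_0$ this says that
$E$ is $H$-invariant. So $\cE(u)=eE$ is a well defined smooth bundle.
\end{proof}

\section{Starting the proof of Theorem A}\label{s.start}

For $(v,E)\in\cG_j$, let $L(v,E)$ be the space $\RR v\oplus E$ with the metric pulled
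back by the exponential map. Let $\cZ_j$ be the set of $(v,E)$ for which the
immersion $\exp:L(v,E)\to M$ is totally geodesic. It is closed and invariant, and
$Z$ is the union of the projections of $\cZ_1,\dots,\cZ_{n-2}$. Thus $Z$ is closed.

Assume from now on that $Z$ has positive measure. By ergodicity, one of these sets
$\cZ_j$ projects onto $T^1M$. Let $\cY\subset\cZ_j$ and $y_0=(v_0,E_0)$ be given by
Lemma~\ref{l.invariance}, and put $L_0=L(y_0)$.

\subsection{Constructing Killing fields}

\begin{lemma}\label{l.killing}
The geodesic $\gamma_{v_0}$ is an orbit of a one-parameter group of isometries
of $L_0$.
\end{lemma}

\begin{proof}
Let $y=(v,E)\in\cY$ and $L=L(y)$. A curve in $\cY$ with tangent vector
$\zeta\in T_y\cY$ deforms $L$ through totally geodesic immersions. Let $Y_\zeta$ be
the normal part of the variation field. Each geodesic of $L$ follows this deformation
through geodesics of $M$, and along it the Jacobi operator preserves $TL$ and
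$TL^\perp$. So $Y_\zeta$ is a Jacobi field along \emph{every} geodesic of $L$.
Given $\zeta_1,\zeta_2\in T_y\cY$, define a vector field $K$ on $L$ by
\[
\langle K,x\rangle=\langle\nabla_xY_{\zeta_1},Y_{\zeta_2}\rangle
-\langle Y_{\zeta_1},\nabla_xY_{\zeta_2}\rangle,\qquad x\in TL .
\]
The right hand side is a Wronskian, so it is constant along geodesics. Hence $K$ is
a Killing field of $L$.

Let $F(y)\subset T_vT^1M$ be the span of the vectors $(K,\nabla_vK)$ obtained in this
way. It is the image of a smooth bundle map defined on $\Lambda^2T\cY$. It is
invariant under $D\varphi_t$, because Killing fields are Jacobi fields. Since
$\cY\to T^1M$ is a submersion, the $Y_\zeta$ restrict to all the Jacobi fields along
$\gamma_v$ that are normal to $L$. Since $\dim L<n$, some Wronskian is nonzero. Thus
$F(y)\not\subset\ker\alpha$.

The bundle $F$ is continuous on the open invariant set where its rank is maximal.
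This set contains $y_0$. Choose times $t_i\to+\infty$ along which the orbit of $y_0$
converges to $y_0$, so that $D\varphi_{t_i}F(y_0)\to F(y_0)$. Put
$E^{cs}=\RR X\oplus E^s$. Under $D\varphi_{t_i}$, a complement of $F(y_0)\cap E^{cs}$
in $F(y_0)$ approaches $E^u$. Therefore the limit $F(y_0)$ is the sum of a subspace
of $E^{cs}$ and a subspace of $E^u$. It follows that $F(y_0)$ contains a vector
$X+\xi$ with $\xi\in E^s$. Applying $D\varphi_{t_i}$ once more gives $X\in F(y_0)$.
So some Killing field of $L_0$ equals $\dot\gamma_{v_0}$ along $\gamma_{v_0}$.
\end{proof}

\subsection{Homogeneity of the submanifolds}

\begin{proposition}\label{p.symmetric}
The manifold $L_0$ is a symmetric space, and $M$ has a parallel eigenvalue.
\end{proposition}

\begin{proof}
Consider the points $y=(v,E)\in\cY$ for which there is an isometry $L_0\to L(y)$
taking $v_0$ to $v$. Such an isometry is a linear isometry in exponential
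coordinates, so these points form a closed set. By Lemma~\ref{l.killing} it contains
the orbit of $y_0$. Hence it is all of $\cY$.

Each $u\in T^1L_0$ determines the point $(u,TL_0\cap u^\perp)$ of $\cG_j$. As $TL_0$
is parallel along $L_0$, vectors in the same strong stable or strong unstable
manifold of $T^1L_0$ determine asymptotic points. Every $u$ is joined to $v_0$ by
finitely many stable, unstable and flow segments in $T^1L_0$. By
Lemma~\ref{l.invariance}(2), the point determined by $u$ lies in $\cY$.

We conclude that the isometry group of $L_0$ is transitive on $T^1L_0$. Such a
manifold is symmetric~\cite{Sz}. Its Jacobi operator is then parallel along
$\gamma_{v_0}$, and Lemma~\ref{l.eigenvalue} applies to any of its eigenvectors.
\end{proof}

Theorem~\ref{t.main} is now a consequence of the next statement, whose proof takes
the remaining three sections.

\begin{theorem}\label{t.eigenvalue}
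A closed negatively curved manifold with a parallel eigenvalue is locally symmetric.
\end{theorem}

\section{Enlarging the symmetry of the flow}\label{s.embed}

There are finitely many parallel eigenvalues and they are negative. Rescale the
metric so that the least one is $-1$. Let $\cE$ be a corresponding bundle, of rank
$k$. Put
\[
\Pi(v)=\RR v\oplus\cE(v),\qquad N(v)=\Pi(v)^\perp,\qquad m=\dim N=n-1-k .
\]
If $m=0$ the curvature is constant, so we assume $m>0$. There is a smooth invariant
splitting $TT^1M=\cD\oplus\cV$, where
\[
\cV=\{(y,z):y,z\in N\},\qquad \cD=\RR X\oplus\cD^+\oplus\cD^-,\qquad
\cD^\pm=\{(w,\pm w):w\in\cE\}.
\]
On $\cD^\pm$ the flow acts by parallel transport multiplied by $e^{\pm t}$.

\subsection{A foliation by hyperbolic spaces}

For a section $w$ of $\cE$, the $N$-component of $\nabla w$ depends only on the value
of $w$ at the point. It vanishes on $X$. For $y,z\in v^\perp$ it has the form
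\begin{equation}\label{e.A}
(\nabla_{(y,z)}w)^N=A_wz-A_w'y,
\end{equation}
where $A_w:v^\perp\to N$ is linear in $w$. Here and below, $w$ is taken parallel when
we differentiate along the flow. To check \eqref{e.A}, write the left hand side as
$A_wz+\tilde A_wy$. Along a variation through geodesics with Jacobi field $Y$, the
$t$-derivative of $A_wY'+\tilde A_wY$ is $(R(v,Y)w)^N$. This does not involve $Y'$,
so $A_w'+\tilde A_w=0$.

\begin{lemma}\label{l.parallel}
We have $A_wu=0$ for all $w,u\in\cE$. Hence $\Pi$ is parallel along $\cD$.
\end{lemma}

\begin{proof}
The $\cV$-component of the bracket is an invariant tensor $\Lambda^2\cD\to\cV$.
Let $w,u\in\cE$ be parallel along a geodesic, and evaluate this tensor on $e^t(w,w)$
and $e^{-t}(u,-u)$. By \eqref{e.bracket} and \eqref{e.A}, we find that
\[
(A_wu+A_uw)+(A_wu-A_uw)'
\]
is a normal Jacobi field. It is bounded, so it vanishes. Exchanging $w$ and $u$, we
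see that both summands vanish. Thus $A_wu=-A_uw$, and this field is parallel.

Next evaluate the tensor on $e^t(w,w)$ and $e^t(u,u)$. This shows that $e^{2t}A_wu$
is a Jacobi field, so $R_vA_wu=-4A_wu$. If $A_wu$ were nonzero somewhere, it would be
nonzero at a vector with dense orbit. By Lemma~\ref{l.eigenvalue}, $-4$ would be a
parallel eigenvalue, contrary to our normalization.
\end{proof}

\begin{lemma}\label{l.leaves}
We have $\Pi(u)=\Pi(v)$ for every unit vector $u\in\Pi(v)$, and $k$ is odd. The
distribution $\cD$ is integrable. Its leaves are locally unit tangent bundles of
totally geodesic $(k+1)$-manifolds of curvature $-1$.
\end{lemma}

\begin{proof}
In a fiber $T_x^1M$, the space $\Pi$ is constant along curves tangent to $\cE$. The
curves of this kind that start at $v$ therefore stay in the unit sphere of $\Pi(v)$.
That sphere has dimension $k$, so they fill a neighborhood of $v$ in it. The first
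claim follows by connectedness.

The Euler class of $\cE$ on $T_x^1M\cong S^{n-1}$ vanishes, because $0<k<n-1$. On the
unit sphere of $\Pi(v)$ the bundle $\cE$ is the tangent bundle. So $k$ is odd.

By the first claim, $R(w,u)u=-w$ for all orthonormal $u,w\in\Pi$. By polarization,
$R$ agrees on $\Pi$ with the tensor of constant curvature $-1$. Now
\eqref{e.bracket} and Lemma~\ref{l.parallel} show that $\cD$ is involutive. On a leaf,
$\pi$ has constant rank, and its image is locally a submanifold with parallel
tangent space $\Pi$.
\end{proof}

\subsection{The transverse operators}

From now on $A_w$ is regarded as an endomorphism of $N$, and $G_w=A_w-A_w^*$. When
$w$ is a fixed unit vector we drop the subscript. We write $R$ for $R_v|_N$.

Let $w\in\cE(v)$ be a unit vector, and put $v_\theta=v\cos\theta+w\sin\theta$ and
$w_\theta=-v\sin\theta+w\c\!os\theta$.\footnote{That is, $w_\theta=dv_\theta/d\theta$.}
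Extend $w$ to a local unit section, and differentiate the identity
$\Pi(v_\theta)=\Pi(v)$ in a vertical direction $z\in N$. The derivative of $v_\theta$
is $(\cos\theta+\sin\theta\,A_w)z$ modulo $\Pi$. The derivative of $\Pi$ at $v$ is the
map $\Pi\to N$ that sends $v$ to $z$ and $u\in\cE$ to $A_uz$. Hence, for $u\in\cE(v)$
orthogonal to $w$,
\begin{equation}\label{e.circle}
\begin{aligned}
A_{w_\theta}(v_\theta)\,(\cos\theta+\sin\theta\,A_w)&=-\sin\theta+\cos\theta\,A_w,\\
A_u(v_\theta)\,(\cos\theta+\sin\theta\,A_w)&=A_u .
\end{aligned}
\end{equation}

Let $\tau:\Lambda^2\cV\to\cD$ be the $\cD$-component of the bracket. For a local
section $w$ of $\cE$, consider the $1$-forms
$\sigma_w^\pm(y,z)=\frac12\langle w,y\pm z\rangle$. They vanish on $\cV$, so
$d\sigma_w^\pm=-\sigma^\pm_w\circ\tau$ on $\cV$, which depends only on the value of
$w$. Define endomorphisms $C_w^\pm$ of $\cV$ by
\[
d\sigma_w^\pm|_\cV=\omega(C_w^\pm\,\cdot,\cdot).
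\]
If $w$ is parallel along the flow, then $\varphi_t^*\sigma^\pm_w=e^{\pm t}\sigma^\pm_w$.
Therefore
\begin{equation}\label{e.weight}
D\varphi_t^{-1}\,C_w^\pm(\varphi_tv)\,D\varphi_t=e^{\pm t}C_w^\pm(v).
\end{equation}
Put $C_w=C_w^++C_w^-$. Since $\sigma_w^++\sigma_w^-=\langle w,D\pi\,\cdot\rangle$,
formula \eqref{e.A} gives the matrix of $C=C_w$ in the coordinates $(y,z)$:
\begin{equation}\label{e.C}
C=\begin{pmatrix}A^*&0\\-G'&A\end{pmatrix}.
\end{equation}
For a field $T$ of endomorphisms of $\cV$, let $\dot T$ be the derivative at $t=0$ of
$D\varphi_t^{-1}T(\varphi_tv)D\varphi_t$. By the Jacobi equation,
$\dot T=T'+[T,\left(\begin{smallmatrix}0&1\\-R&0\end{smallmatrix}\right)]$. From
\eqref{e.weight} and \eqref{e.C} we get $\ddot C=C$ and
\begin{equation}\label{e.Cdot}
\dot C=C^+-C^-=\begin{pmatrix}A'&-G\\-G''-AR+RA^*&A'^*\end{pmatrix}.
\end{equation}

\begin{lemma}\label{l.spectrum}
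For every unit $w\in\cE$, the operators $C^\pm$ are nilpotent, and all eigenvalues
of $A$ and of $C$ are $\pm i$.
\end{lemma}

\begin{proof}
The eigenvalues of $C^\pm$ are bounded, so they vanish by \eqref{e.weight}. In
particular $2\tr A=\tr C=0$ everywhere. By \eqref{e.circle},
\[
\frac d{d\theta}\log\det(\cos\theta+\sin\theta\,A)=\tr A_{w_\theta}(v_\theta)=0
\]
for small $\theta$. So $\det(a+bA)^2=(a^2+b^2)^m$ as polynomials in $a$ and $b$.
\end{proof}

\subsection{The algebra of local symmetries}

Define a quadratic form on $T^1M$ by $g^+(y,z)=|(y+z)^{\cE}|^2$. It is a metric on
$\cD^+$, and $\varphi_t^*g^+=e^{2t}g^+$. Consider the structure that consists of $X$,
$\alpha$, $\omega$, the projections onto $\cD^+$, $\cD^-$ and $\cV$, the tensor $\tau$,
and the projective class of the $1$-jet of $g^+$. A local diffeomorphism preserves
the last item when it multiplies $g^+$ by a constant. The geodesic flow preserves
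the whole structure.

\begin{lemma}
This structure is rigid.
\end{lemma}

\begin{proof}
Suppose that a complex endomorphism of rank one annihilates the tensors in the list.
It kills $X$ and is block diagonal. Its blocks on $\cD^+$ and $\cD^-$ are dual under
$\omega$, so both vanish. Thus it has the form $\xi\mapsto\vartheta(\xi)Y$ with
$Y\in\cV_\CC$, and it annihilates the $2$-forms $\omega$ and $d\sigma^\pm$ on $\cV$.
This means that the contractions of these forms with $Y$ are multiples of
$\vartheta$. So $Y$ is an eigenvector of both $C^+$ and $C^-$. By nilpotency $CY=0$,
which contradicts Lemma~\ref{l.spectrum}. Now apply Section~\ref{ss.rigid}.
\end{proof}

Let $\cO$ be given by Theorem~\ref{t.gromov}. Fix a periodic point $p\in\cO$ of period
$T$, and let $\psi=\varphi_T$. Let $\hat\fg$ be the algebra of germs of Killing fields
at $p$. It contains $X$ in its center, and $\psi$ acts on it by push-forward. The
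formula $\mathcal L_\xi g^+=2\chi(\xi)g^+$ defines a $\psi$-invariant character $\chi$
of $\hat\fg$ with $\chi(X)=1$. Put $\fg=\ker\chi$, and let
$\fg_0\subset\fn\subset\fl$ be the subalgebras of $\fg$ defined by the conditions
\[
\xi(p)=0,\qquad \xi(p)\in\RR X,\qquad \xi(p)\in\cD,
\]
respectively. If a $1$-form $\sigma$ is preserved by Killing fields $\xi$ and $\eta$,
then
\begin{equation}\label{e.MC}
d\sigma(\xi,\eta)=\sigma([\xi,\eta]).
\end{equation}
We regard $\alpha_p$ as a linear form on $\hat\fg$.

\begin{lemma}\label{l.onto}
The values of $\fg$ span $T_pT^1M$. Restriction to the leaf of $\cD$ through $p$
defines a surjective homomorphism $r:\fl\to\so(k+1,1)$.
\end{lemma}

\begin{proof}
If the first claim fails, then $\chi$ vanishes on the fields of $\hat\fg$ that vanish
at $p$. It then defines a $D\psi$-invariant covector at $p$ with $\chi(X)=1$. By
hyperbolicity, $\chi=\alpha_p$. But $\chi$ vanishes on brackets, so \eqref{e.MC} gives
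$\omega=0$, which is false.

Fields in $\fl$ are tangent to the leaf through $p$. On the leaf they preserve $X$,
$\cD^\pm$, $g^+$ and $\omega$, and hence a Riemannian metric. A germ with these
properties that vanishes at $p$ is determined by its linear part on $\cD^+$, which
lies in $\so(k)$. So such germs form a space of dimension at most $2k+1+\dim\so(k)$.
By Lemma~\ref{l.leaves} this space is the algebra $\so(k+1,1)$ of infinitesimal
isometries of hyperbolic space. This defines $r$.

Let $h\in\so(k+1,1)$ generate the transvections along $\gamma_p$, scaled so that
$\ad h$ has eigenvalues $0,\pm2$. By the first claim, $r(\fl)+\so(k)=\so(k+1,1)$. So
$r(\fl)$ contains an element of $h+\so(k)$. Decomposing $r(\fl)$ by the real parts of
the eigenvalues of this element, we see that it contains the $\pm2$ eigenspaces of
$\ad h$. These generate $\so(k+1,1)$.
\end{proof}

Two consequences will be used. An ideal of $\fg$ contained in $\fg_0$ is zero, since
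its fields vanish on the open local orbit of $p$. And by \eqref{e.MC},
\begin{equation}\label{e.n}
\fn=\{\xi\in\fg:\alpha_p([\xi,\fg])=0\}.
\end{equation}
Let $\fk=\ker r\subset\fg_0$, and let $B$ be the Killing form of $\fg$.

\begin{lemma}\label{l.semisimple}
The algebra $\fg$ is semisimple, and $\fl=\fs\oplus\fk$ is a direct sum of ideals with
$\fs\cong\so(k+1,1)$. Regarding $h$ as an element of $\fs$, the form $\alpha_p$ is a
nonzero multiple of $B(h,\cdot)$. In particular, $\fn$ is the centralizer of $h$.
\end{lemma}

\begin{proof}
Suppose that the radical of $\fg$ is nonzero, and let $\mathfrak i$ be the last
nonzero term of its derived series. This is a $\psi$-invariant abelian ideal. Then
$r(\mathfrak i\cap\fl)=0$, so the $D\psi$-invariant subspace $\mathfrak i(p)$ does not
contain $X$. By hyperbolicity it lies in $\ker\alpha$. By \eqref{e.n},
$\mathfrak i\subset\fn\cap\ker\alpha_p=\fg_0$, a contradiction. So $\fg$ is semisimple.

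Write $\alpha_p=B(\lambda,\cdot)$. By \eqref{e.n}, $\fn$ is the centralizer of
$\lambda$. So $\lambda$ lies in the centralizer $\mathfrak c$ of $\fk$ in $\fl$, which
is an ideal of $\fl$. The intersection $\mathfrak z=\mathfrak c\cap\fk$ is an abelian
ideal of $\fl$, so $B(\mathfrak z,[\fl,\fl])=0$. Since $\omega$ is nonzero on $\cD$, we
have $B(\lambda,[\fl,\fl])\ne0$. Therefore $r(\lambda)\ne0$, and $r$ maps
$\mathfrak c$ onto the simple algebra $\so(k+1,1)$. Its kernel $\mathfrak z$ is central
in $\mathfrak c$. Hence $\fs=[\mathfrak c,\mathfrak c]$ is isomorphic to $\so(k+1,1)$,
and $\fl=\fs\oplus\fk$. This sum is $B$-orthogonal and $\psi$-invariant.

Write $\lambda=\lambda_\fs+\lambda_\fk$. Both terms are fixed by $\psi$. As $\alpha_p$
vanishes on $\fk$, the form $B(\lambda_\fk,\cdot)$ vanishes on $\fl$. It is thus a
$D\psi$-invariant linear form on $\fg/\fl\cong\cV_p$. By hyperbolicity it is zero, so
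$\lambda\in\fs\cap\fn=\RR h\oplus\so(k)$. Finally, $\lambda$ is orthogonal to
$\so(k)\subset\fg_0$, so it is a multiple of $h$.
\end{proof}

\begin{proposition}\label{p.dichotomy}
One of the following holds.
\begin{itemize}
\item[(i)] We have $k=1$ and $m=4$. At every periodic point $p\in\cO$, the space
$\cV_p$ consists of the values of an $\fs$-submodule $S\otimes W$ of $\fg$. Here $S$ is
the $4$-dimensional irreducible module of $\fs\cong\mathfrak{sl}_2(\RR)$, and $W$ is a
trivial module of dimension $2$.
\item[(ii)] $C_w^+C_u^+=C_w^-C_u^-=0$ for all $w,u\in\cE$, at every point of $T^1M$.
\end{itemize}
\end{proposition}

\begin{proof}
The element $h$ belongs to an $\mathfrak{sl}_2$-triple in $\fs$, so $\ad h$ is
diagonalizable with integer eigenvalues. The $\fs$-module $\fg/\fl$ has no zero
weight, because $\fn\subset\fl$. Hence all its weights are odd, and $\fl$ is the sum
of the even eigenspaces.

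Subtract from $h$ a multiple of $X$ to get a Killing field that vanishes at $p$. Its
linear part preserves the tensors of the structure. Up to sign, it acts on
$T_pT^1M=\fg/\fg_0$ as $\ad h$. It follows that $\cV_p$ is the sum of the odd
eigenspaces, and that $\cD^\pm$ have weights $\pm2$ for a suitable sign of $h$. Since
$\omega$ and $\tau$ have weight zero, $C_w^\pm$ shifts weights by $\mp2$. If the only
odd weights are $\pm1$, then the identities in (ii) hold at $p$.

A Cartan subalgebra of $\fg_\CC$ containing $h$ lies in $\fs_\CC\oplus\fk_\CC$. So the
roots and coroots of $\fs_\CC$ are roots and coroots of $\fg_\CC$. Since $k$ is odd,
$\fs_\CC=\so(k+2,\CC)$ has type $B_{(k+1)/2}$, and $h$ is one of its coroots. The
weights of $h$ are therefore Cartan integers. If one of them has absolute value at
least $3$, then the simple ideal containing $\fs_\CC$ has type $G_2$. In that case
$k=1$, and $h$ is the coroot of a short root of $G_2$. The odd part of $\fg$ has
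weights $\pm1,\pm3$, each of multiplicity two, so it is $S\otimes W$ and $m=4$.

The points of $\cO$ are locally isomorphic, so the same alternative occurs at all
periodic points of $\cO$. These points are dense, and (ii) is a closed condition.
\end{proof}

We call (i) the exceptional case and (ii) the Clifford case.

\section{The exceptional case}\label{s.exceptional}

We show that alternative (i) is impossible. Assume that it holds, so that $n=6$.
Let $N^+\subset N_\CC$ be the generalized $i$-eigenspace of $A$. It has dimension two.
Extend the metric bilinearly, and consider on $N^+$ the Hermitian form
\[
q(z)=i\langle Gz,\bar z\rangle .
\]

\begin{lemma}\label{l.definite}
The form $q$ is definite at some periodic point $p\in\cO$.
\end{lemma}

\begin{proof}
Choose a unit section $w$ of $\cE$ over a fiber $T^1_xM\cong S^5$. The operator $A^2+1$
has square zero, and its image is $A$-invariant. So its rank is $0$ or $2$. If the
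rank were always $2$, then $TS^5$ would be the sum of a line bundle and two plane
bundles. All such bundles over $S^5$ are trivial, but $S^5$ is not parallelizable.
Hence $A^2=-1$ at some point. There $Az=iz$ on $N^+$, and $q(z)=-2|z|^2$. Since $N^+$
is continuous, $q$ remains definite nearby in $T^1M$.
\end{proof}

\begin{lemma}
The form $q$ is not definite at any periodic point $p\in\cO$.
\end{lemma}

\begin{proof}
The forms $\sigma^\pm$ are preserved by $\fg$, and at $p$ they vanish on $\fn$ and on
$\cV$. So they are $B$-dual to opposite root vectors $\xi_\pm\in\fs$. Let $\xi_0$ be dual
to $\alpha_p$, and put $\xi_1=\xi_++\xi_-$ and $\xi_2=\xi_+-\xi_-$. These three elements
are orthogonal, and $B(\xi_2,\xi_2)=-B(\xi_1,\xi_1)$. By \eqref{e.MC}, the forms $\omega$,
$\omega(C\cdot,\cdot)$ and $\omega(\dot C\cdot,\cdot)$ on $S\otimes W$ are
$B(\xi_j\cdot,\cdot)$ for $j=0,1,2$. In particular $C=\xi_0^{-1}\xi_1$.

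Since $i$ is an eigenvalue of $C$, the element $\xi_1-i\xi_0$ is singular on $S_\CC$,
and hence nilpotent. So $B(\xi_1,\xi_1)=B(\xi_0,\xi_0)>0$. Thus $\xi_2$ is elliptic and
$\xi_1\pm i\xi_0$ are its root vectors. Let $e_3,e_1,e_{-1},e_{-3}$ be a weight basis of
$S_\CC$ for $\xi_2$, numbered so that $\xi_1-i\xi_0$ raises the index. The operator
$C-i=\xi_0^{-1}(\xi_1-i\xi_0)$ kills $e_3$ and maps $e_{-1}$ to a nonzero multiple of
$e_3$. Its generalized kernel is therefore
\[
(e_3\otimes W_\CC)\oplus(e_{-1}\otimes W_\CC).
\]

On $S\otimes W$ we have $B=\epsilon\otimes\epsilon'$, where $\epsilon$ is the invariant
symplectic form of $S$ and $\epsilon'$ is a symplectic form on $W$. The Hermitian form
$Q(x)=i\epsilon'(x,\bar x)$ has signature $(1,1)$. The Hermitian form
$i\epsilon(e,\bar e)$ is, up to a factor, the third symmetric power of a form of
signature $(1,1)$. So it is diagonal in the weight basis with alternating signs, and
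it has the same sign on $e_3$ and $e_{-1}$. The eigenvalues of $\xi_2$ on these two
vectors are imaginary with opposite signs. Hence, for
$Y=e_3\otimes x'+e_{-1}\otimes x$,
\begin{equation}\label{e.signature}
i\,\omega(\dot CY,\bar Y)=aQ(x')-bQ(x),\qquad ab>0 .
\end{equation}

By \eqref{e.C} and \eqref{e.Cdot}, the vertical vectors $(0,z)$ with $z\in N^+$ form a
$C$-invariant plane in the generalized kernel, and on this plane
\eqref{e.signature} equals $q$. Suppose that $q$ is definite. Changing the signs of
$q$ and $Q$ if necessary, we may assume that $q$, $a$ and $b$ are positive. The plane
is not $e_3\otimes W_\CC$, since $Q$ is indefinite. So it contains a vector
$Y=e_3\otimes x'+e_{-1}\otimes x$ with $x\neq0$. Applying $C-i$, we see that it also
contains $e_3\otimes x$, and so $Q(x)>0$. Subtracting a multiple of $e_3\otimes x$ from
$Y$, we can make $x'$ orthogonal to $x$ for $Q$. Then $Q(x')\le0$, and
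\eqref{e.signature} is negative at $Y$. This is a contradiction.
\end{proof}

The two lemmas exclude the exceptional case.

\section{The Clifford case}\label{s.clifford}

We now know that alternative (ii) of Proposition~\ref{p.dichotomy} holds.

\subsection{The operators $A_w$ are orthogonal complex structures}

\begin{lemma}\label{l.clifford}
For a unit vector $w\in\cE$ we have $A^2=-1$ and $A'G+GA'^*=0$. For orthonormal
$w,u\in\cE$, the operators $A_w$ and $A_u$ anticommute, and $A_wA_u$ is
skew-symmetric.
\end{lemma}

\begin{proof}
Alternative (ii) gives $\dot C_wC_u+C_w\dot C_u=0$ and $\dot C^2=-C^2$. By \eqref{e.C}
and \eqref{e.Cdot}, the upper right block of the second identity is $A'G+GA'^*=0$.
The upper right block of the first is $G_wA_u+A_w^*G_u=0$, that is,
\[
A_wA_u=A_w^*A_u^* .
\]
For $u=w$ this says that $A^2$ is symmetric. By Lemma~\ref{l.spectrum}, $A^2=-1$.
Polarizing, we get $A_wA_u=-A_uA_w$ for $u\perp w$. Then
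$(A_wA_u)^*=A_uA_w=-A_wA_u$.
\end{proof}

\begin{lemma}\label{l.skew}
Each $A_w$ is skew-symmetric.
\end{lemma}

\begin{proof}
Suppose first that $k>1$, and let $w,u\in\cE(v)$ be orthonormal. By \eqref{e.circle}
with $\theta=\pi/2$, the operators at $v_{\pi/2}$ associated with $w_{\pi/2}$ and $u$ are
$A_w$ and $-A_uA_w$. Their product is $-A_wA_uA_w=-A_u$, and it is skew-symmetric by
Lemma~\ref{l.clifford}.

Now let $k=1$. On a fiber $T^1_xM\cong S^{2l+1}$, where $m=2l$, choose a unit section
$w$ of $\cE$. Its flow is a free circle action whose orbits are great circles of
length $2\pi$. (Such flows are studied by Gluck and Gu~\cite{GG}.) The form
$\eta=\langle w,\cdot\rangle$ is a connection form for this action, and
$d\eta=\langle G\cdot,\cdot\rangle$ on $N$. By the Gysin sequence, the $l$-th power of
the Euler class generates the top integral cohomology of the quotient. So
\[
\Big|\int\eta\wedge(d\eta)^l\Big|=(2\pi)^{l+1}=l!\,2^l\operatorname{vol}(S^{2l+1}).
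\]
The integrand is $l!\Pf(G)$ times the volume form. From $A^2=-1$ we get
\[
G^*G=4+(A+A^*)^2 .
\]
Hence $\Pf(G)$ has constant sign, and $|\Pf(G)|\ge2^l$ with equality only where
$A+A^*=0$. The value of the integral forces equality everywhere.
\end{proof}

\subsection{Showing that the metric is locally symmetric}

Fix a unit vector $w\in\cE$. By Lemma~\ref{l.skew}, $G=2A$ and $A'^*=-A'$. So
Lemma~\ref{l.clifford} says that $A'$ commutes with $A$. Differentiating $A^2=-1$
shows that $A'$ also anticommutes with $A$. Therefore $A'=0$, and \eqref{e.Cdot} becomes
\[
\dot C=\begin{pmatrix}0&-2A\\-AR-RA&0\end{pmatrix}.
\]
The upper left block of $\ddot C=C$ now reads $3AR+RA=-A$. Taking adjoints gives
$3RA+AR=-A$. So $AR=RA$, and $R=-\frac14$ on $N$.

Thus $R_v$ equals $-1$ on $\cE$ and $-\frac14$ on $N$. Both bundles are parallel along
geodesics, so $(\nabla_vR)(\cdot,v)v=0$ for all $v$. This implies $\nabla R=0$; see
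\cite[Proposition~2.35]{Bes}. Theorem~\ref{t.eigenvalue} is proved. In a negatively
curved locally symmetric space of dimension at least three, every vector is tangent
to a totally geodesic hyperbolic plane. So $Z=T^1M$, and the proof of
Theorem~\ref{t.main} is complete.

\begin{proof}[Proof of Corollary~\ref{c.main}]
The set $Z$ is closed, so it has positive measure. By Theorem~\ref{t.main}, $M$ is
locally symmetric. Each closed totally geodesic submanifold lies in a maximal one.
There are infinitely many maximal ones, since the unit vectors tangent to finitely
many of them form a closed null set. If $M$ is real or complex hyperbolic, it is
therefore arithmetic by \cite{BFMS1,BFMS2}. In the other cases all lattices are
arithmetic~\cite{Cor,GS}.
\end{proof}

\end{document}
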